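\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lema}[thm]{Lemma}
\newtheorem{propo}[thm]{Proposition}
\newtheorem{remark}[thm]{Remark}

\numberwithin{equation}{section}

\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}

\allowdisplaybreaks

\keywords{Wave map, Yang--Mills field, energy supercritical equation, blow-up, critical norm,
$\e$-regularity, non-radiative solution}

\subjclass[2020]{Primary: 35L71; Secondary: 35B44, 35B65, 58J45.}

\begin{document}

\title[Blow-up of the critical norm]{Blow-up of the critical norm at the optimal rate\\
for supercritical equivariant wave maps\\ and Yang--Mills fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study finite time singularities of smooth equivariant wave maps and Yang--Mills fields in all
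energy supercritical dimensions. We prove an $\e$-regularity theorem for the scaled energy in backward
light cones, with no assumption on the form of the singularity. Its main consequence is that the critical
Sobolev norm of a solution blowing up at time $T$ is at least $c|\log(T-t)|^{1/2}$ for all $t$ near $T$,
with $c$ independent of the solution. The known explicit self-similar singularities attain this rate.
\end{abstract}

\maketitle

\section{Introduction and preliminaries}

Equivariant wave maps in $n$ space dimensions, and equivariant Yang--Mills fields in $n+2$ space
dimensions, are governed by the scalar equation
\begin{equation} \label{eq}
\psi_{tt}-\psi_{rr}-\frac{n-1}{r}\psi_r+\frac{f(\psi)}{r^2}=0, \qquad f=gg'.
\end{equation}
Here $g$ is a multiple of $\sin\psi$ for maps into a sphere, of $\sinh\psi$ for maps into a hyperbolic
space, and of $\psi(2-\psi)$ for Yang--Mills fields. A smooth solution has the form $\psi=r^{\ell}u$,
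where the integer $\ell\ge1$ is determined by $g$, and $u(t,x)$ is smooth and radial in $x\in\R^d$,
$d=n+2\ell$. The energy in the ball of radius $R$ is
$$
E(t,R)=\int_0^R e(t,r)\,r^{n-1}dr, \qquad e=\psi_t^2+\psi_r^2+\frac{g(\psi)^2}{r^2}.
$$
The equation is invariant under dilations of $(t,r)$, and so is the \emph{critical norm}
$$
\|\vec u(t)\|=\big\|\big(u(t),u_t(t)\big)\big\|_{\dot H^{n/2}\times\dot H^{n/2-1}(\R^d)}.
$$
We consider $n\ge3$, when the energy is supercritical and does not control this norm.

Singularities do form in this range. Self-similar ones were found by Shatah \cite{Sh}, Turok and Spergel
\cite{TS}, Cazenave, Shatah and Tahvildar-Zadeh \cite{CST}, and, in closed form in all supercritical
dimensions, by Bizo\'n and Biernat \cite{BB}. Their stability has been studied extensively since the work
of Donninger \cite{Do}; see \cite{DO,Gl} and the references there. For $n\ge7$, Ghoul, Ibrahim and Nguyen
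\cite{GIN} constructed wave maps that concentrate faster than self-similarly.

Far less is known about an \emph{arbitrary} singularity. If $n=2$, a fixed amount of energy must stay in
the backward light cone of the singular point \cite{ShTZ}, and this is the basis of the bubbling analysis
of Struwe \cite{St2}. For the supercritical harmonic map heat flow there is a scale invariant analogue
\cite{St1}, but it rests on a monotonicity formula with no known counterpart for \eqref{eq}. The closest
earlier result is due to Dodson and Lawrie \cite{DL}. They proved that corotational wave maps from
$\R^{1+3}$ to $S^3$ or $\mathbb H^3$ with bounded critical norm are global and scatter. Thus, for these two
equations, the norm is unbounded along some sequence of times tending to a blow-up time. Theorems of this
kind for radial waves with a power nonlinearity go back to Kenig and Merle \cite{KM} and Duyckaerts, Kenig
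and Merle \cite{DKM}. For power nonlinearities in $\R^3$, Duyckaerts and Roy \cite{DR} showed that the norm
actually tends to infinity. For some radial Schr\"odinger equations, Merle and Rapha\"el \cite{MR} bounded
it from below by a power of a logarithm.

Our purpose is to decide whether, and how fast, the critical norm must diverge at a singularity of
\eqref{eq}. We prove that, for all $n\ge3$ and all the models above, every smooth solution blowing up at a
finite time $T$ satisfies
\begin{equation} \label{goal}
\liminf_{t\to T}\frac{\|\vec u(t)\|}{|\log(T-t)|^{1/2}}\ge c>0,
\end{equation}
where $c$ depends only on the equation; see Theorem \ref{thm:main}. In comparison with \cite{DL}, this
covers every supercritical dimension and the Yang--Mills equation, holds along all times, and gives a rate.
The rate is optimal for corotational maps into the sphere and for Yang--Mills fields, in each dimension.
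Unlike \cite{DL}, we do not treat rough data or scattering.

The bound \eqref{goal} comes from an $\e$-regularity theorem for the scaled energy
$\rho^{2-n}E(T-\rho,\rho)$. As is customary in partial regularity theory (see e.g.\ \cite{Lin}), we divide a
sequence of solutions by their small amplitudes and compare them with a linear solution. A hyperbolic
equation offers no smoothing, and energy could be lost in this limit in three ways: in incoming waves of
high frequency, in outgoing waves of high frequency, or in a nonlinear core sitting on the axis. Incoming
waves can be traced back to the smooth past of the solution, and the equations for their derivatives form
a closed system. Outgoing waves are not controlled, but they do not enter the energy flux through an
outgoing light cone. Finally, a core would have to live for a very long time on its own scale. It would
then produce a non-radiative solution of finite energy, and we show that such solutions are trivial.

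\subsection{Assumptions and a continuation criterion}
We fix integers $n\ge3$, $\ell\ge1$ and a real function $g\in C^\infty(\R)$ with zero set $Z$, and assume
the following.
\begin{itemize}
\item[(G1)] $0\in Z$, and $g'(z)^2=\ell(\ell+n-2)$ for all $z\in Z$. If $\ell$ is odd, then $g$ is odd.
\item[(G2)] Either $g$ is periodic, or $\liminf_{|y|\to\infty}yg'(y)/g(y)>1$ and
$|g^{(i)}|\le C_i(1+|g|)$ for all $i\ge1$.
\end{itemize}
Put $\gamma=(n-1)/2$. Given $z\in Z$, we write
$$
H(v)=\gamma(\gamma-1)v+f(z+v).
$$
The set $Z$ is finite modulo the periods of $g$, so only finitely many functions $H$ occur. Uniformly in
$z$, and for each $i\ge1$,
\begin{gather}
\dist(y,Z)\lesssim|g(y)|\lesssim|y|\exp(C|y|), \label{g1}\\
|H(v)|\lesssim\big(1+g(z+v)^2\big)|v|, \qquad |H^{(i)}(v)|\lesssim1+g(z+v)^2, \label{g2}\\
g(z+v)^2-vf(z+v)\le C\min(|v|,|v|^3). \label{g3}
\end{gather}
The first two lines are immediate from (G1) and (G2). The left-hand side of \eqref{g3} equals
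$g\,(g-vg')$. It is $O(|v|^3)$ for bounded $v$, and for large $|v|$ it is $O(|v|)$ in the periodic case and
negative otherwise.

In terms of $u$, equation \eqref{eq} reads
$$
u_{tt}-\Delta u=\mathcal N(x,u):=-|x|^{-\ell-2}\big(f(|x|^\ell u)-f'(0)|x|^\ell u\big), \qquad x\in\R^d.
$$
For a suitable smooth function $h$, the right-hand side is $|x|^{\ell-2}u^2h(|x|^\ell u)$ if $\ell$ is even,
and $|x|^{2\ell-2}u^3h(|x|^{2\ell}u^2)$ if $\ell$ is odd. We say that a smooth solution on $[0,T)$,
$T<\infty$, \emph{blows up at} $T$ if $u$ has no smooth extension to $[0,T]\times\R^d$. No condition at
spatial infinity is imposed, so $\|\vec u(t)\|$ is allowed to be infinite; our lower bounds are in fact
local.

\begin{propo} \label{prop:cont}
Let $\psi$ be a smooth solution on $[0,T)$. Assume that for every $a<\ell$ there is $C_a$ such that
$E(t,r)\le C_ar^{n-2+2a}$ whenever $r$ and $T-t$ are small enough. Then $\psi$ does not blow up at $T$.
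\end{propo}

\begin{proof}
In this proof constants may depend on the solution. The conservation law
$\partial_t(r^{n-1}e)=2\partial_r(r^{n-1}\psi_t\psi_r)$ and the Cauchy--Schwarz inequality give
\begin{gather}
E(t',R)\le E(t,R+|t-t'|), \label{en}\\
|\psi(t,r)-\psi(t,r')|\le r^{-(n-2)/2}E(t,r')^{1/2}, \qquad 0<r\le r'. \label{cs}
\end{gather}
Summing \eqref{cs} over dyadic intervals, we get $|\psi|\lesssim r^a$ for $0\le t<T$, bounded $r$, and every
$0<a<\ell$. Thus on bounded sets, uniformly in $t$, the function $\psi$ is bounded and $u$ is bounded in
$L^q$ for every $q<\infty$.

Fix $L\ge1$ and $m\ge1$, and take all norms over the ball $|x|\le L+T-t$. A spatial derivative of
$\mathcal N(x,u)$ of order at most $m$ is bounded by a sum of terms $(1+|u|)^C\prod_s|\nabla^{i_s}u|$ with
$i_s\ge1$ and $\sum_s i_s\le m$. By the Gagliardo--Nirenberg inequality,
$$
\|\nabla^iu\|_{L^{q_i}}\lesssim\|u\|_{L^q}^{1-\frac i{m+1}}\|u\|_{H^{m+1}}^{\frac i{m+1}}, \qquad
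\frac1{q_i}=\frac{i}{2(m+1)}+\frac1q\Big(1-\frac i{m+1}\Big).
$$
For large $q$ we have $\sum_s1/q_{i_s}<1/2$, so $\|\mathcal N(\cdot,u)\|_{H^m}\lesssim1+\|u\|_{H^{m+1}}$.
The linear energy estimate and Gronwall's lemma now bound $(u,u_t)$ in $H^{m+1}\times H^m$ on $[0,T)$.
Since $L$ and $m$ are arbitrary, $u$ extends smoothly to $t=T$.
\end{proof}

\subsection{Structure of the paper and notation}
Section \ref{sec:cone} contains the estimates for incoming waves and a lemma on free waves.
In Section \ref{sec:axis} we classify non-radiative solutions and exclude concentration of energy on the
axis. These ingredients are combined in Section \ref{sec:decay} into a decay estimate for the scaled
energy. The $\e$-regularity theorem and the main results are in Section \ref{sec:main}. For periodic $g$
and $n\le4$ we also obtain there a scale invariant \emph{upper} bound for the energy.
Section \ref{sec:appl} restates the results in geometric terms and shows that they are sharp.

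The notation $X\lesssim Y$ means $X\le CY$, and $X\simeq Y$ means $X\lesssim Y\lesssim X$. Unless we say
otherwise, constants depend only on $n$, $g$ and the exponents involved. We use the null coordinates
$$
\xi=r-t, \qquad \eta=r+t, \qquad 2\partial_\xi=\partial_r-\partial_t, \qquad 2\partial_\eta=\partial_r+\partial_t,
$$
and we fix $\mu_0=d^{-2}$.

\section{Estimates in a backward light cone} \label{sec:cone}

For $z\in Z$, $v=\psi-z$ and $\phi=r^\gamma v$, equation \eqref{eq} becomes
\begin{equation} \label{phi}
\phi_{rr}-\phi_{tt}=4\phi_{\xi\eta}=r^{\gamma-2}H(v).
\end{equation}
The energy flux through an outgoing ray $\xi=\mathrm{const}$ is given by
\begin{equation} \label{flux}
\frac{d}{dt}E(t,t+\xi)=\Big(4\psi_\eta^2+\frac{g(\psi)^2}{r^2}\Big)r^{n-1}\Big|_{r=t+\xi}.
\end{equation}
In this section and in Section \ref{sec:decay} the vertex of the cone is at the origin, and $\psi$ is a
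smooth solution on
$$
K(S,\tau)=\{(t,r):0\le r\le-t,\ -S\le t\le-\tau\}, \qquad 0<\tau\le S/2.
$$
Its scaled energy is $\Theta(\rho)=\rho^{2-n}E(-\rho,\rho)$. By \eqref{en},
\begin{equation} \label{mono}
\Theta(\rho)\le(\rho'/\rho)^{n-2}\,\Theta(\rho'), \qquad \rho\le\rho'.
\end{equation}

\subsection{Pointwise bounds}
Let $\bar\psi(\rho)=2\int_{1/2}^1\psi(-\rho,\rho s)\,ds$.

\begin{lema} \label{lem:point}
Let $\tau\le1\le S$, let $z\in Z$ be a zero nearest to $\bar\psi(1)$, and put $v=\psi-z$. If $\e,\mu>0$ and
$\Theta(\rho)\le\e\rho^\mu$ for $1\le\rho\le S$, then on $K(S,\tau)$
\begin{equation} \label{point}
r^{n-2}v(t,r)^2+\int_0^{-t}\Big(e+\frac{v^2}{s^2}\Big)(t,s)\,s^{n-1}ds\lesssim\e(1+|t|)^{n-2+\mu}.
\end{equation}
Moreover, $|g(\psi(-\rho,r))|\lesssim1+\Theta(\rho)$ for $\rho/3\le r\le\rho$.
\end{lema}

\begin{proof}
At some point of $[\rho/2,\rho]$ we have $|g(\psi(-\rho,\cdot))|\lesssim\Theta(\rho)^{1/2}$. Since
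$|g'|\lesssim1+|g|$, the variation of $g(\psi(-\rho,\cdot))$ on $[\rho/3,\rho]$ is
$O(\Theta(\rho)^{1/2}+\Theta(\rho))$. This proves the last assertion.

Taking $\rho=1$ in the first observation and using \eqref{g1} and \eqref{cs}, we get
$|\bar\psi(1)-z|\lesssim\sqrt\e$. Further, $|\bar\psi'(\rho)|\lesssim\Theta(\rho)^{1/2}/\rho$, and
$\Theta(\rho)\le\e\rho^{2-n}$ for $\rho\le1$. Hence
$$
|\bar\psi(\rho)-z|^2\lesssim\e\rho^{2-n}(1+\rho)^{n-2+\mu}.
$$
By \eqref{cs}, $|\psi(-\rho,r)-\bar\psi(\rho)|^2\lesssim r^{2-n}E(-\rho,\rho)$ for $r\le\rho$, and the
pointwise part of \eqref{point} follows. The integral part then follows from Hardy's inequality
$\int_0^\rho v^2r^{n-3}dr\lesssim\int_0^\rho v_r^2r^{n-1}dr+\rho^{n-2}v(\rho)^2$.
\end{proof}

\subsection{Derivatives of incoming waves}
Let $\Gamma_\xi$ be the segment $-\xi/2\le\eta\le0$ of the outgoing ray with parameter $\xi$. On
$\Gamma_\xi$ we have $\xi/2\le|t|\le3\xi/4$ and $|t|/3\le r\le|t|$. Fix any number $B\ge1$ with
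\begin{equation} \label{B}
\sum_{i=1}^dS^i\sup_{\Gamma_S}|\partial_\eta^i\psi|\le B,
\end{equation}
and define, for $\mu>0$,
$$
\Theta^*_\mu(R)=\max\Big\{\sup_{R\le\rho\le S}(R/\rho)^\mu\Theta(\rho),\ (R/S)^\mu B^2\Big\}.
$$
This quantity is invariant under dilations and non-increasing in $\mu$, and $R^{-\mu}\Theta^*_\mu(R)$ is
non-increasing in $R$. At a given scale $R$ we consider two situations.
\begin{itemize}
\item[(A)] $\mu_0\le\mu<2\ell$ and $\Theta^*_{\mu_0}(R)\le1$. Here we set $k=d$ and $b=\mu/2+1$.
\item[(B)] $n\le4$, $g$ is periodic and $\mu=1/2$. Here we set $k=2$ and $b=\mu/2$.
\end{itemize}
In both, $b<k-\gamma$. Only (A) is needed for \eqref{goal}.

\begin{lema} \label{lem:inc}
Let $\tau\le1/2$, $S\ge1$, and assume {\rm(A)} or {\rm(B)} with $R=1$. Let $\e=\Theta^*_\mu(1)$ and let $v$
be as in Lemma \ref{lem:point}. Then on $\Gamma_\xi$, $1\le\xi\le S$,
$$
\sum_{i=0}^k\xi^i|\partial_\eta^iv|+\sum_{i=0}^{k-1}\xi^i|\partial_\eta^iH(v)|\lesssim\sqrt\e\,\xi^b.
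$$
\end{lema}

Propagating derivatives along one family of characteristics is a classical idea in one space dimension,
cf.\ \cite{RR}. The point here is uniformity in $S$, although the amplitude may grow with $\xi$.

\begin{proof}
Put $M_i(\xi)=\xi^i\sup_{\Gamma_\xi}|\partial_\eta^iv|$, $M=M_0+\dots+M_k$, and
$$
\Lambda(\xi)=\Big(1+\sup_{\Gamma_\xi}g(\psi)^2\Big)(1+M_0)^{k-2}, \qquad P=\Lambda M_0^{1/k}M^{1-1/k}.
$$
By Lemma \ref{lem:point}, $M_0\lesssim\sqrt\e\,\xi^{\mu/2}$. Under (B), $\Lambda\lesssim1$. Under (A), we
may also apply that lemma with $(\e,\mu)$ replaced by $(1,\mu_0)$. This gives
$\Lambda\lesssim\xi^{(k+2)\mu_0/2}\le\xi^{1/k}$. So in both cases
\begin{equation} \label{Lam}
\Lambda^kM_0\lesssim\sqrt\e\,\xi^b.
\end{equation}

The Landau--Kolmogorov inequality on $\Gamma_\xi$ yields $M_i\lesssim M_0^{1-i/k}M^{i/k}$. In particular
$M_i\lesssim P$ for $i<k$. For $1\le i<k$, the derivative $\partial_\eta^iH(v)$ is a sum of terms
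$H^{(p)}(v)\,\partial_\eta^{i_1}v\cdots\partial_\eta^{i_p}v$ with $1\le p\le i$ and $i_1+\dots+i_p=i$. By
\eqref{g2}, which also covers $i=0$,
\begin{equation} \label{Hd}
\xi^i|\partial_\eta^iH(v)|\lesssim\Lambda M_0^{1-i/k}M^{i/k}\le P, \qquad 0\le i<k.
\end{equation}

Next we differentiate \eqref{phi} in $\eta$ and integrate along an incoming ray:
\begin{equation} \label{trans}
\partial_\eta^k\phi(\xi,\eta)=\partial_\eta^k\phi(S,\eta)
-\frac14\int_\xi^S\partial_\eta^{k-1}\big(r^{\gamma-2}H(v)\big)(\sigma,\eta)\,d\sigma.
\end{equation}
If $(\xi,\eta)\in\Gamma_\xi$, then $(\sigma,\eta)\in\Gamma_\sigma$ for $\sigma\ge\xi$. Consequently
$$
M(\xi)\lesssim\Big(\frac\xi S\Big)^{k-\gamma}M(S)+P(\xi)
+\int_\xi^S\Big(\frac\xi\sigma\Big)^{k-\gamma}P(\sigma)\frac{d\sigma}\sigma.
$$
The number $X=\sup_{1\le\xi\le S}\xi^{-b}M(\xi)$ is finite. We have
$M(S)\le M_0(S)+B\lesssim\sqrt\e\,S^b$, and $P(\xi)\lesssim\e^{1/(2k)}X^{1-1/k}\xi^b$ by \eqref{Lam}.
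Since $b<k-\gamma$, it follows that $X\lesssim\sqrt\e+\e^{1/(2k)}X^{1-1/k}$. Thus $X\lesssim\sqrt\e$, and
\eqref{Hd} gives the remaining bound.
\end{proof}

\subsection{Free waves near the vertex}
For a free wave, smoothness of the incoming part is enough for regularity at the vertex.

\begin{lema} \label{lem:free}
Let $D\ge3$, and let $U$ be a locally integrable radial solution of $U_{tt}=\Delta U$ in the open cone
$\{|x|<-t\}\subset\R^{1+D}$. Assume that $\partial_\eta^iU$ is bounded on $\{1<\xi<5,\ -1/2<\eta<0\}$ for
every $i\ge0$. Then $U$ and $\nabla_{t,x}U$ are bounded on the part of the cone where $\xi<1/4$.
\end{lema}

\begin{proof}
Average $U(t-s,x)$ over small $s>0$ against a mollifier. The result is a solution that is smooth in $t$,
hence smooth. It satisfies the assumed bounds on $\{1<\xi<4,\ -7/16<\eta<0\}$, and local $L^1$ bounds,
uniformly in the mollifier. It therefore suffices to estimate a smooth $U$ in terms of these bounds.

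Let $\zeta(t)$ be smooth, equal to $0$ for $t\le-2$ and to $1$ for $t\ge-1$. Then
$(\partial_t^2-\Delta)(\zeta U)=2\partial_t(\zeta'U)-\zeta''U$. For $t>0$ the forward fundamental solution
is a multiple of $\chi_+^{-\alpha}(t^2-|x|^2)$, where $\alpha=(D-1)/2$ and $\chi_+^{-\alpha}$ is the
standard homogeneous distribution supported in $[0,\infty)$; see \cite[Section 6.2]{Ho}. Since
$(t_0-t)^2-r^2=(t_0-\eta)(t_0+\xi)$, for $-1/4<t_0<0$ the value $U(t_0,0)$ is a constant multiple of
$2I_1'(t_0)-I_2(t_0)$, where
$$
I_p(t_0)=\iint\chi_+^{-\alpha}(t_0-\eta)\,(t_0+\xi)^{-\alpha}\,\zeta^{(p)}(t)\,U\,r^{D-1}\,d\xi\,d\eta.
$$
Here $1\le\xi<4$, so $t_0+\xi\ge3/4$. Split $I_p$ by a smooth partition of unity in $\eta$ into parts with
$\eta<-3/8$ and $\eta>-7/16$. In the first part the kernel is smooth and the integration is over a fixed
compact subset of the open cone. In the second, every factor but the first has bounded derivatives of all
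orders in $t_0$ and $\eta<0$, and we may integrate by parts in $\eta$ as often as we wish. Hence $U(t_0,0)$
and $U_t(t_0,0)$ are bounded on $(-1/4,0)$.

Finally, apply Asgeirsson's mean value theorem \cite[Section 7.3]{Ho} to $U(t+y_1,x)$ as a function of
$(x,y)\in\R^D\times\R^D$. It says that the means over $\{|x|=r,\,y=0\}$ and $\{x=0,\,|y|=r\}$ coincide, that is
$$
U(t,r)=c_D\int_{-1}^1U(t+rs,0)(1-s^2)^{(D-3)/2}\,ds.
$$
As $-\xi\le t+rs\le\eta<0$, the lemma follows.
\end{proof}

\section{Absence of energy concentration on the axis} \label{sec:axis}

\subsection{Non-radiative solutions}
For a function $\Phi$ on $\R\times(0,\infty)$ we write $\|\Phi(r)\|=\sup_t|\Phi(t,r)|$. Let $W$ be
continuous and $\Phi\in C^1$, with $W$ and $r^{-1/2}\Phi$ bounded on $\{r\ge r_0\}$ for each $r_0>0$. We
call $\Phi$ \emph{non-radiative with coefficient} $W$ if, for both signs,
\begin{equation} \label{nr}
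(\Phi_r\pm\Phi_t)(t,r)=-\int_r^\infty(W\Phi)\big(t\mp(\sigma-r),\sigma\big)\frac{d\sigma}{\sigma^2}.
\end{equation}
The principle that solutions without radiation should be stationary comes from the channels of energy
method \cite{DKM,DL}. In the present setting it can be proved without exterior energy inequalities, so the
parity of $n$ plays no role. We take a norm in the time variable first and are left with a Hardy type
operator in $r$, a scheme used for radial spherical means in \cite{CNR}. Namely, \eqref{nr} implies
\begin{equation} \label{hardy}
\max\big(\|\Phi_t(r)\|,\|\Phi_r(r)\|\big)\le\int_r^\infty\|W(\sigma)\|\,\|\Phi(\sigma)\|\frac{d\sigma}{\sigma^2}.
\end{equation}

\begin{lema} \label{lem:liou}
Let $z\in Z$ and $|V(t,r)|\le Cr^{-(n-2)/2}$ on $\R\times(0,\infty)$. Assume that $\Phi=r^\gamma V$ is
non-radiative with coefficient $H(V)/V$, and that
$\int_0^\infty\big(V_r^2+r^{-2}g(z+V)^2\big)(0,r)\,r^{n-1}dr<\infty$. Then $V=0$.
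\end{lema}

\begin{proof}
By (G1), $H'(0)=\nu(\nu+1)$ with $\nu=\gamma+\ell-1\ge1$. All coefficients occurring below tend to
$\nu(\nu+1)$ as $r\to\infty$, uniformly in $t$. We write $\Delta_h\Psi(t,r)=\Psi(t+h,r)-\Psi(t,r)$.

\noindent\textbf{Step 1.} \emph{If $\Psi$ is non-radiative with such a coefficient $W$, and
$\|\Psi(r)\|=O(r^{-\beta})$ at infinity for some $\beta>\nu$, then $\Psi=0$.}
Choose $r_0$ so that $w:=\sup_{r\ge r_0}\|W(r)\|<\beta(\beta+1)$, and let
$A=\sup_{r\ge r_0}r^\beta\|\Psi(r)\|$. Integrating \eqref{hardy} from infinity gives
$A\le wA/(\beta(\beta+1))$. Thus $A=0$. For $r<r_0$ use \eqref{hardy} and Gronwall's lemma.

\noindent\textbf{Step 2.} \emph{We have $\|\Phi(r)\|=O(r^{1/2-\nu})$ at infinity.}
For $\delta>0$ let $\omega_\delta(r)=r^{1/2-\nu}+\delta r^{1/2}$. Then
$A_\delta=\sup_{r\ge1}\|\Phi(r)\|/\omega_\delta(r)$ is finite. If the claim fails, then $A_\delta\to\infty$
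as $\delta\to0$. Pick $t_\delta$ and $r_\delta\ge1$ with
$|\Phi(t_\delta,r_\delta)|\ge A_\delta\omega_\delta(r_\delta)/2$. Necessarily $r_\delta\to\infty$. The functions
$$
\Psi_\delta(t,r)=\Phi(t_\delta+r_\delta t,r_\delta r)/\Phi(t_\delta,r_\delta)
$$
are non-radiative and bounded by $2\max(r^{1/2-\nu},r^{1/2})$ for $r\ge1/r_\delta$. By \eqref{hardy} they
are locally equicontinuous. A subsequence converges to a function $\Psi$ which obeys the same bound for all
$r>0$, has $\Psi(0,1)=1$, and is non-radiative with the constant coefficient $\nu(\nu+1)$.

All differences $\Delta_h^i\Psi$ are non-radiative with that coefficient. By \eqref{hardy} and induction,
$\|\Delta_h^i\Psi(r)\|=O(r^{1/2-i})$ at infinity. Step 1 gives $\Delta_h^i\Psi=0$ for $i>\nu+1/2$ and all
$h$. Being bounded in $t$, the function $\Psi$ is therefore independent of $t$. Then \eqref{nr} gives
$\Psi=c_1r^{\nu+1}+c_2r^{-\nu}$, and the bound on $\Psi$ forces $c_1=c_2=0$. This contradicts $\Psi(0,1)=1$.

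\noindent\textbf{Step 3.} The function $\Delta_h\Phi$ is non-radiative with coefficient
$\int_0^1H'(V+s\Delta_hV)\,ds$. By Step 2 and \eqref{hardy} it is $O(r^{-1/2-\nu})$, so it vanishes by
Step 1. Hence $Q=z+V$ is a stationary solution of \eqref{eq} on $r>0$. The function
$\Pi=r^n(Q'^2-r^{-2}g(Q)^2)$ satisfies the Pohozaev identity
$$
\Pi'=-(n-2)\,r^{n-1}\big(Q'^2+r^{-2}g(Q)^2\big).
$$
So $\Pi$ is monotone, while $\int_0^\infty|\Pi|\,dr/r<\infty$ by assumption. Thus $\Pi=0$, $Q$ is constant,
and $V=0$.
\end{proof}

\subsection{A virial argument}
Quantities associated with a solution $\psi_j$ carry the index $j$.

\begin{propo} \label{prop:axis}
Let $\psi_j$ be smooth solutions on $[-2,2]\times[0,1]$, let $z_j\in Z$ and $v_j=\psi_j-z_j$. Assume that
$$
\int_0^1\Big(e_j+\frac{v_j^2}{r^2}\Big)r^{n-1}dr\le\e_j, \qquad |t|\le2,
$$
where $\e_j>0$ and either $\e_j\to0$ or $\e_j\to\infty$. Then
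$$
\lim_{\rho\to0}\,\limsup_{j\to\infty}\frac1{\e_j}\int_{-1}^1E_j(t,\rho)\,dt=0.
$$
\end{propo}

\begin{proof}
For small $\rho$ take a smooth function $0\le\chi\le1$, equal to $1$ on $[0,\rho]$ and to $0$ on
$[\sqrt\rho,1]$, with $|r\chi'|\lesssim1/|\log\rho|$. We use the classical Morawetz type multiplier
$(r\psi_r+\gamma v)\chi$. Omitting $j$ and integrating by parts,
\begin{align*}
\frac d{dt}\int\psi_t(r\psi_r+\gamma v)\chi\,r^{n-1}dr
&=-\frac12\int e\,\chi\,r^{n-1}dr+\gamma\int\big(g(\psi)^2-vf(\psi)\big)\chi\,r^{n-3}dr\\
&\quad-\int\Big[\frac r2\Big(\psi_t^2+\psi_r^2-\frac{g(\psi)^2}{r^2}\Big)+\gamma v\psi_r\Big]\chi'\,r^{n-1}dr.
\end{align*}
In view of \eqref{g3} this gives
$$
\frac1{\e_j}\int_{-1}^1E_j(t,\rho)\,dt\lesssim\sqrt\rho+\frac1{|\log\rho|}+\int_{-1}^1Y_j(t)\,dt,
$$
where $Y_j=\e_j^{-1}\int_0^1\min(|v_j|,|v_j|^3)\,r^{n-3}dr$. We must show that $\int_{-1}^1Y_j\,dt\to0$.

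\noindent\textbf{Case 1.} $\e_j\to\infty$. Then $Y_j\lesssim\e_j^{-1/2}$ by the Cauchy--Schwarz inequality.

\noindent\textbf{Case 2.} $\e_j\to0$. Put $\lambda_j=\e_j^{1/(n-2)}$. The hypothesis and \eqref{cs} give
\begin{equation} \label{core}
|v_j(t,\lambda_jr)|\lesssim r^{-(n-2)/2}, \qquad 0<r\le1/\lambda_j.
\end{equation}
Hence the integrand in
\begin{equation} \label{Y}
Y_j(t)=\int_0^{1/\lambda_j}\min(|v_j|,|v_j|^3)(t,\lambda_jr)\,r^{n-3}dr
\end{equation}
is dominated by $C\min(r^{n/2-2},r^{-n/2})$, which is integrable because $n\ge3$. In particular
$Y_j\lesssim1$. Suppose the claim fails. Then, along a subsequence and for some $c>0$, we have $Y_j\ge c$ on
a subset of $[-1,1]$ of measure at least $c$.

Let $\phi_j=r^\gamma v_j$. By Fubini's theorem there is $s_j\in[1/4,1/2]$ such that the functions
$q_j(t)=\e_j^{-1}|\nabla_{t,r}\phi_j(t,s_j)|^2$, extended by zero outside $[-2,2]$, are bounded in $L^1$.
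By the weak type bound for the Hardy--Littlewood maximal operator $\mathcal M$, we can choose
$t_j\in[-1,1]$ with
$$
Y_j(t_j)\ge c, \qquad \mathcal Mq_j(t_j-s_j)+\mathcal Mq_j(t_j+s_j)\lesssim1/c.
$$
Set $V_j(t,r)=v_j(t_j+\lambda_jt,\lambda_jr)$, $\Phi_j=r^\gamma V_j$ and $L_j=s_j/\lambda_j$. The solutions
$z_j+V_j$ have energy at most $1$. Together with \eqref{core}, this makes the $V_j$ locally bounded and
equicontinuous on $\R\times(0,\infty)$. After shifting by periods and passing to a subsequence, $z_j=z$ and
$V_j\to V$ locally uniformly. The limit satisfies \eqref{core} and the energy condition of Lemma
\ref{lem:liou}.

Integrating \eqref{phi} along light rays, we find
\begin{align*}
(\partial_r\pm\partial_t)\Phi_j(t,r)&=\big[(\partial_r\pm\partial_t)\Phi_j\big]\big(t\mp(L_j-r),L_j\big)\\
&\quad-\int_r^{L_j}\sigma^{\gamma-2}H(V_j)\big(t\mp(\sigma-r),\sigma\big)\,d\sigma.
\end{align*}
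We have $|\nabla\Phi_j(t,L_j)|^2=\lambda_jq_j(t_j+\lambda_jt)$. So, for fixed $A>0$,
$$
\int_{|t\pm L_j|\le A}|\nabla\Phi_j(t,L_j)|^2dt\le2A\lambda_j\,\mathcal Mq_j(t_j\mp s_j)\to0.
$$
Thus the first term on the right tends to zero in $L^2_{\rm loc}$. By \eqref{core}, the integrand in the
second term is $O(\sigma^{-3/2})$, uniformly in $j$, as long as $r$ stays away from zero. It follows that
$\Phi=r^\gamma V$ satisfies \eqref{nr} with $W=H(V)/V$ in the sense of distributions. The right-hand side
of \eqref{nr} is continuous, so $\Phi\in C^1$. Lemma \ref{lem:liou} gives $V=0$. By dominated convergence in
\eqref{Y}, $Y_j(t_j)\to0$, a contradiction.
\end{proof}

\section{Decay of the scaled energy} \label{sec:decay}

We return to the setting of Section \ref{sec:cone}.

\begin{propo} \label{prop:decay}
Let $0<\mu'<\mu$. Every sufficiently small $\delta>0$, depending only on $n,g,\mu,\mu'$, has the following
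property. Let $R\le\delta S$ and let $\psi$ be a smooth solution on $K(S,\delta R)$. Assume that either
\begin{center}
{\rm(A)} holds and $\Theta^*_\mu(R)\le\delta$, \qquad or \qquad {\rm(B)} holds and $\Theta^*_\mu(R)\ge1/\delta$.
\end{center}
Then $\Theta^*_\mu(\theta R)\le\theta^{\mu'}\Theta^*_\mu(R)$ for some $\theta\in[\delta,1/2]$.
\end{propo}

\begin{proof}
The property persists when $\delta$ decreases. Suppose it fails for $\delta=1/j$ and all large $j$. After
scaling and passing to a subsequence, we have counterexamples $\psi_j$ with $R=1$ and $S_j\to\infty$, all
of type (A) or all of type (B). The numbers $\e_j=\Theta^*_{\mu,j}(1)$ tend to $0$ or to $\infty$,
respectively, and
\begin{equation} \label{contra}
\Theta^*_{\mu,j}(\theta)>\theta^{\mu'}\e_j, \qquad 1/j\le\theta\le1/2.
\end{equation}
Take $v_j$ from Lemma \ref{lem:point}, and put $w_j=v_j/\sqrt{\e_j}$. Let $l=\ell$ under (A) and $l=0$ under
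(B), and let $\kappa=l(l+n-2)$.

\noindent\textbf{Step 1.} \emph{The linear limit.}
By \eqref{point}, the $w_j$ are bounded and equicontinuous on compact subsets of $\{0<r\le-t\}$. So we may
assume that $w_j\to w$ uniformly on such sets. Then also
$$
f(\psi_j)/\sqrt{\e_j}\to\kappa w, \qquad g(\psi_j)^2/\e_j\to\kappa w^2,
$$
by Taylor's formula under (A), and because $f$ and $g$ are bounded under (B). Hence $w$ solves \eqref{eq}
with $f(\psi)$ replaced by $\kappa w$. Equivalently, $U=r^{-l}w$ is a radial free wave in dimension
$D=n+2l$, away from the axis. By \eqref{point}, $U/r$ and $\nabla U$ are locally square integrable in the
open cone of $\R^{1+D}$. The axis has zero capacity as $D\ge3$, so $U$ is a free wave in the whole open cone.

\noindent\textbf{Step 2.} \emph{Regularity of the limit.}
Let $\Phi=r^\gamma w$ and consider the strip $\xi\ge1$, $-1/2<\eta<0$. Lemma \ref{lem:inc} gives
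\begin{equation} \label{sym}
\partial_\eta^i\Phi=O(\xi^{\gamma+b-i})
\end{equation}
for $i\le k$. Divide \eqref{trans} by $\sqrt{\e_j}$. By the same lemma, the boundary term is
$O(S_j^{\gamma+b-k})$ and the integrand is $O(\sigma^{\gamma+b-k-1})$, where $\gamma+b-k<0$. Passing to the
limit in the sense of distributions in $\eta$, we obtain
$$
\partial_\eta^k\Phi(\xi,\eta)=-\frac{\gamma(\gamma-1)+\kappa}{4}\int_\xi^\infty
\partial_\eta^{k-1}(r^{-2}\Phi)(\sigma,\eta)\,d\sigma.
$$
Differentiating this identity shows by induction that \eqref{sym} holds for all $i$. Lemma \ref{lem:free}
therefore applies to $U$. With $l'=\max(l,1)$ it yields
\begin{equation} \label{wreg}
4w_\eta^2+\kappa w^2/r^2\le Cr^{2l'-2}, \qquad \xi<1/4.
\end{equation}
In the rest of the proof $C$ may depend on $w$.

\noindent\textbf{Step 3.} \emph{Convergence of the incoming derivative.}
Since $k\ge2$, Lemma \ref{lem:inc} implies that $\partial_\eta w_j\to\partial_\eta w$ uniformly on
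$\Gamma_1$. By \eqref{phi},
$$
\partial_\eta(r^\gamma w_j)(\xi,\eta)=\partial_\eta(r^\gamma w_j)(1,\eta)
-\frac1{4\sqrt{\e_j}}\int_\xi^1\big(r^{\gamma-2}H(v_j)\big)(\sigma,\eta)\,d\sigma.
$$
By Step 1, the convergence $\partial_\eta w_j\to\partial_\eta w$ is thus uniform on compact subsets of
$\{r>0,\ \xi\le1,\ -1/2\le\eta\le0\}$.

\noindent\textbf{Step 4.} \emph{The energy near the vertex.}
Fix $0<\rho'<\rho<1/16$. Choose $t_j\in[-3\rho,-2\rho]$ with
$$
E_j(t_j,\rho')\le\frac1\rho\int_{-3\rho}^{-2\rho}E_j(t,\rho')\,dt.
$$
Follow the outgoing ray from $(t_j,\rho')$ until it meets $r=-t$. This happens at time
$(t_j-\rho')/2\le-\rho$. On this segment $\rho'\le r\le2\rho$ and $\xi<1/4$. By \eqref{en}, $E_j(-\rho,\rho)$
is at most $E_j(t_j,\rho')$ plus the flux \eqref{flux} through the segment. Steps 1 and 3 and \eqref{wreg} give
$$
\limsup_{j\to\infty}\frac{E_j(-\rho,\rho)}{\e_j}\le
\limsup_{j\to\infty}\frac1{\rho\e_j}\int_{-3\rho}^{-2\rho}E_j(t,\rho')\,dt+C\rho^{n-2+2l'}.
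$$
By \eqref{point}, Proposition \ref{prop:axis} applies, after scaling, on the rectangle
$[-7\rho/2,-3\rho/2]\times[0,\rho/2]$. So the first term on the right tends to zero as $\rho'\to0$.
Since $\mu<2l'$, we conclude that
$$
\limsup_{j\to\infty}\Theta_j(\rho)/\e_j\le C\rho^\mu, \qquad 0<\rho\le1;
$$
the range $\rho\ge1/16$ is covered by \eqref{mono}. For fixed $\theta$, again by \eqref{mono}, the supremum
of $\rho^{-\mu}\Theta_j(\rho)$ over $[\theta,1]$ is controlled by its values at finitely many dyadic
points. Hence $\limsup_j\Theta^*_{\mu,j}(\theta)/\e_j\le C\theta^\mu$, with $C$ independent of $\theta$.
For small $\theta$ this contradicts \eqref{contra}.
\end{proof}

\section{Energy and critical norm at a singularity} \label{sec:main}

Let now $\psi$ be a smooth solution on $[0,T)$, and put $S=T/2$. For $t_0\in[3T/4,9T/8]$, the translate
$\psi(t_0+\cdot,\cdot)$ is smooth on $K(S,\tau)$ whenever $\tau>(t_0-T)_+$. Its segment $\Gamma_S$
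corresponds to a subset of $[3T/8,7T/8]\times[T/8,T/4]$, so one number $B$ satisfies \eqref{B} for all these
$t_0$. We denote the associated quantities by $\Theta(t_0;\rho)$ and $\Theta^*_\mu(t_0;R)$, and abbreviate
$$
\Theta(\rho)=\Theta(T;\rho)=\rho^{2-n}E(T-\rho,\rho), \qquad 0<\rho\le T.
$$
For $t<T$ and $0<\delta<1$, the vertex $t_0=t+r$ satisfies $r/\delta>(t_0-T)_+/\delta$, and \eqref{mono} gives
\begin{equation} \label{vertex}
r^{2-n}E(t,r)\le\delta^{2-n}\,\Theta(t+r;r/\delta),
\end{equation}
provided $r$ and $T-t$ are small.

\subsection{An $\e$-regularity theorem}

\begin{thm} \label{thm:eps}
Assume {\rm(G1)} and {\rm(G2)}. There is $\delta_0>0$, depending only on $n$ and $g$, such that a smooth
solution on $[0,T)$ with
$$
\liminf_{R\to0}\ \sup_{R\le\rho\le T/2}(R/\rho)^{\mu_0}\,\Theta(\rho)<\delta_0
$$
does not blow up at $T$.
\end{thm}

\begin{proof}
Take $\delta_0$ from Proposition \ref{prop:decay} with $(\mu,\mu')=(\mu_0,\mu_0/2)$. Since
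$(R/S)^{\mu_0}B^2\to0$, there is $R_1\le\delta_0S$ with $\Theta^*_{\mu_0}(T;R_1)<\delta_0$. By continuity
the same holds with $T$ replaced by any $t_0$ near $T$.

Fix such a $t_0$ and apply Proposition \ref{prop:decay} repeatedly. As long as $R_i>(t_0-T)_+/\delta_0$, we
get a next radius $R_{i+1}\in[\delta_0R_i,R_i/2]$ with
$\Theta^*_{\mu_0}(t_0;R_{i+1})\le\delta_0(R_{i+1}/R_1)^{\mu_0/2}$. Between consecutive radii we use the
monotonicity of $R^{-\mu_0}\Theta^*_{\mu_0}$. This gives
\begin{equation} \label{first}
\Theta^*_{\mu_0}(t_0;\rho)\le(\rho/R_1)^{\mu_0/2}, \qquad (t_0-T)_+/\delta_0<\rho\le R_1.
\end{equation}

Next let $1/2<a<\ell$. Choose $\mu\in(2a,2\ell)$, and take $\delta\le\delta_0$ from Proposition
\ref{prop:decay} with $\mu'=2a$. Since $\Theta^*_\mu\le\Theta^*_{\mu_0}$, the bound \eqref{first} provides
$R'>0$, independent of $t_0$, such that the hypotheses of that proposition hold at every scale in
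$((t_0-T)_+/\delta,R']$. The same iteration gives $\Theta(t_0;\rho)\lesssim(\rho/R')^{2a}$ at these scales.
By \eqref{vertex}, $E(t,r)\le C_ar^{n-2+2a}$ for small $r$ and $T-t$. Proposition \ref{prop:cont} completes
the proof.
\end{proof}

\subsection{Main results}

\begin{thm} \label{thm:main}
Let $n\ge3$ and assume {\rm(G1)} and {\rm(G2)}. Let $\psi=r^\ell u$ be a smooth solution of \eqref{eq} on
$[0,T)$ that blows up at $T<\infty$. Then, for all $t$ sufficiently close to $T$,
\begin{equation} \label{main1}
\big\|(u(t),u_t(t))\big\|^2_{\dot H^{n/2}\times\dot H^{n/2-1}(\R^d)}
\gtrsim\int_0^1\Big(\psi_t^2+\psi_r^2+\frac{\psi^2}{r^2}\Big)(t,r)\,r\,dr\gtrsim|\log(T-t)|,
\end{equation}
and, for each $2\le q<\infty$,
\begin{equation} \label{main2}
\int_0^1e(t,r)^{q/2}\,r^{q-1}dr\gtrsim|\log(T-t)|.
\end{equation}
The implicit constants depend only on $n$ and $g$, and in \eqref{main2} also on $q$.
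\end{thm}

\begin{proof}
By Theorem \ref{thm:eps} there is $R_0>0$ such that to each $R\le R_0$ corresponds some $\rho\in[R,T/2]$ with
\begin{equation} \label{conc}
\Theta(\rho)\ge\frac{\delta_0}2\Big(\frac\rho R\Big)^{\mu_0}.
\end{equation}
As $\Theta$ is bounded on compact subsets of $(0,T]$, this $\rho$ tends to zero with $R$. We may thus assume
that $\rho\le1/4$.

Fix $t$, and for $i\ge1$ put
$$
\alpha_i=\int_{2^{-i}}^{2^{1-i}}e(t,r)\,r\,dr, \qquad
\beta_i=\int_{2^{-i}}^{2^{1-i}}\Big(\psi_t^2+\psi_r^2+\frac{\psi^2}{r^2}\Big)(t,r)\,r\,dr.
$$
Let $R=2^{-j}\in[T-t,R_0]$ and take $\rho$ as in \eqref{conc}. By \eqref{en},
$E(T-\rho,\rho)\le E(t,2\rho)$. Suppose that $\alpha_i\le c\,2^{\mu_0|i-j|}$ for all $i$. When
$2^{-i}<2\rho$ we have $2^{|i-j|}\le4(\rho/R)(2^i\rho)$. Since $\mu_0<n-2$, it follows that
$$
\Theta(\rho)\lesssim\sum_{2^{-i}<2\rho}(2^i\rho)^{2-n}\alpha_i\lesssim c\Big(\frac\rho R\Big)^{\mu_0}.
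$$
This contradicts \eqref{conc} if $c=c(n,g)>0$ is small enough. So for each integer $j$ with
$T-t\le2^{-j}\le R_0$ there is an index $i$ with $\alpha_i>c\,2^{\mu_0|i-j|}$. A given $i$ can serve only if
$\alpha_i>c$, and then it serves at most $1+2\mu_0^{-1}\log_2(\alpha_i/c)\lesssim\log(1+\alpha_i)$ values of
$j$. Therefore, for $t$ close to $T$,
\begin{equation} \label{count}
\sum_{i:\,\alpha_i>c}\log(1+\alpha_i)\gtrsim|\log(T-t)|.
\end{equation}

For $\alpha_i>c$, H\"older's inequality gives
$\log(1+\alpha_i)\lesssim\alpha_i^{q/2}\lesssim\int_{2^{-i}}^{2^{1-i}}e^{q/2}r^{q-1}dr$. This proves
\eqref{main2}. Further, $\psi^2\lesssim\beta_i$ on $[2^{-i},2^{1-i}]$, so \eqref{g1} yields
$\alpha_i\lesssim\beta_i\exp(C\sqrt{\beta_i})$. Hence $\log(1+\alpha_i)\lesssim\beta_i$, and \eqref{count}
gives the second inequality in \eqref{main1}. Finally, the integral in \eqref{main1} is at most a constant times
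$$
\int_{\R^d}\Big(\frac{|\nabla_{t,x}u|^2}{|x|^{n-2}}+\frac{u^2}{|x|^n}\Big)dx.
$$
The first inequality in \eqref{main1} now follows from Hardy's inequality
$\||x|^{-s}h\|_{L^2}\lesssim\|h\|_{\dot H^s}$, valid for $0\le s<d/2$.
\end{proof}

Situation (B) puts no restriction on the amplitude. It leads to an a priori bound at the critical scaling,
for data of any size.

\begin{thm} \label{thm:two}
Let $3\le n\le4$, and let $g$ be periodic and satisfy {\rm(G1)}. Every smooth solution on $[0,T)$ satisfies
$E(t,r)\lesssim r^{n-2}$ for all sufficiently small $r$ and $T-t$. If it blows up at $T$, then
$E(t,T-t)\simeq(T-t)^{n-2}$ for $t$ close to $T$. The implicit constants depend only on $n$ and $g$.
\end{thm}

\begin{proof}
Take $\delta$ from Proposition \ref{prop:decay} with $(\mu,\mu')=(1/2,1/4)$. Put $R_1=\delta S$ and write
$\Theta^*=\Theta^*_{1/2}(t_0;\cdot)$. For $t_0$ near $T$ we have $\Theta^*(R_1)\le A$, where $A$ depends on
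the solution but not on $t_0$. Let $R_i>(t_0-T)_+/\delta$ be given. If $\Theta^*(R_i)\ge1/\delta$, we take
$R_{i+1}=\theta R_i$ from the proposition. Otherwise we take $R_{i+1}=R_i/2$ and use \eqref{mono}. By induction,
$$
\Theta^*(R_i)\le\max\big\{2^{n-2}/\delta,\ A(R_i/R_1)^{1/4}\big\}.
$$
So $\Theta(t_0;\rho)\lesssim1$ for all small $\rho>(t_0-T)_+/\delta$, and \eqref{vertex} gives the upper bound.

If the solution blows up and $R$ is small, this bound forces $\rho\le LR$ in \eqref{conc}, with
$L=L(n,g)$. By \eqref{mono}, $\Theta(LR)\ge L^{2-n}\delta_0/2$ for all small $R$.
\end{proof}

\begin{remark}
In any dimension, the last argument shows that $\liminf_{\rho\to0}\Theta(\rho)>0$ at each singularity for
which $\Theta$ is bounded. We do not know whether $\Theta$ is always bounded when $n\ge5$ or when $g$ is not
periodic. Theorem \ref{thm:main} does not depend on this.
\end{remark}

\section{Applications to geometric wave equations: optimal blow-up rates} \label{sec:appl}

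Conditions (G1) and (G2) hold in the following cases.
\begin{itemize}
\item[(I)] \textbf{Wave maps}. Let $\omega\colon S^{n-1}\to S^{m-1}$ be a map whose components are spherical
harmonics of degree $\ell$. The corotational case is $\omega=\mathrm{id}$, $\ell=1$. The map
$$
\mathcal U(t,x)=\big(\sin\psi(t,|x|)\,\omega(x/|x|),\ \cos\psi(t,|x|)\big)
$$
from $\R^{1+n}$ to $S^m$ is a wave map exactly when $\psi$ solves \eqref{eq} with
$g=\sqrt{\ell(\ell+n-2)}\,\sin$. Moreover $|\nabla_{t,x}\mathcal U|^2=e$. The same holds for maps into
$\mathbb H^m$, with hyperbolic functions in place of trigonometric ones.

\item[(II)] \textbf{Yang--Mills fields}. Let $N=n+2\ge5$. The $\mathfrak{so}(N)$ connection
$$
\mathcal A_\alpha^{ij}(t,x)=u(t,|x|)\big(x^i\delta_\alpha^j-x^j\delta_\alpha^i\big)
$$
on $\R^{1+N}$ solves the Yang--Mills equation exactly when $\psi=r^2u$ solves \eqref{eq} with $\ell=2$ and
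$g(\psi)=\sqrt{n/2}\,\psi(2-\psi)$; see \cite{CST,Gl}. Its curvature satisfies $|\mathcal F|^2\simeq e/r^2$,
where $|\mathcal F|$ is the Euclidean norm of all components.
\end{itemize}

Apply \eqref{main2} with $q=n$, with $q=2$ followed by Hardy's inequality in $\R^n$, and with $q=N/2$. This
gives the three bounds below.

\begin{coro} \label{cor:geo}
Consider a smooth solution as in {\rm(I)} or {\rm(II)} that blows up at $T<\infty$, and let $t$ be close to
$T$. For wave maps into $S^m$ or $\mathbb H^m$, $n\ge3$,
$$
\|\nabla_{t,x}\mathcal U(t)\|_{L^n(\R^n)}\gtrsim|\log(T-t)|^{1/n}.
$$
For wave maps into $S^m\subset\R^{m+1}$ one also has
$$
\|\nabla_{t,x}\mathcal U(t)\|_{\dot H^{n/2-1}(\R^n)}\gtrsim|\log(T-t)|^{1/2}.
$$
For Yang--Mills fields, $N\ge5$, one has the gauge invariant bound
$$
\|\mathcal F(t)\|_{L^{N/2}(\R^N)}\gtrsim|\log(T-t)|^{2/N}.
$$
\end{coro}

It remains to see that the rates are attained. For every $n\ge3$, the corotational wave map equation into
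$S^n$ and the Yang--Mills equation have the solutions
$$
u=\frac2r\arctan\frac{r}{\sqrt{n-2}\,(T-t)} \qquad\textrm{and}\qquad u=\frac1{a_n(T-t)^2+b_nr^2},
$$
respectively, with suitable $a_n,b_n>0$; see \cite{BB,DO}. Both satisfy
\begin{equation} \label{ss}
|\nabla_{t,x}^iu|\lesssim(T-t+r)^{-\ell-i}, \qquad i\ge0.
\end{equation}
Cut off the data smoothly outside $r\le3T$. The new solution is unchanged for $r\le3T-t$. It is smooth in
$r>t$ for all times, because there \eqref{eq} is a one-dimensional semilinear equation and $\psi$ is locally
bounded by \eqref{en} and \eqref{cs}. So we get a compactly supported solution that blows up at $T$, and it
is enough to estimate its part in $r\le2T$.

Split this part, by a dyadic partition of unity in $T-t+r$, into $O(|\log(T-t)|)$ pieces, with the innermost
cut-off constant near the axis. By \eqref{ss}, the piece at scale $2^{-i}$ has norm $O(2^{\pm i/2})$ in
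$\dot H^{(n\pm1)/2}\times\dot H^{(n\pm1)/2-1}$. The critical inner product of the pieces at scales $2^{-i}$
and $2^{-j}$ is therefore $O(2^{-|i-j|/2})$. Summing and using Theorem \ref{thm:main}, we obtain
$$
\|\vec u(t)\|\simeq|\log(T-t)|^{1/2} \qquad\textrm{as } t\to T.
$$
Thus the exponent $1/2$ in \eqref{goal} cannot be increased, for either equation, in any supercritical
dimension.

\end{document}
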